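\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemm}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\Td}{\mathrm{Td}}

\begin{document}

\title{\bf Chern numbers of connected projective varieties and of their Chern submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the Milnor--Hirzebruch problem: in complex dimension at least three,
every complex cobordism class contains a connected smooth projective variety.
In the same dimensions we solve the generalized problem for the Chern
submanifolds of a vector bundle over such a variety.
\end{abstract}

\section{Introduction}

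Let $\eta$ be a complex vector bundle over a closed stably almost complex
manifold $M^{2n}$. A monomial symmetric function $m_\lambda$ determines a
characteristic class $m_\lambda(\eta)\in U^{2|\lambda|}(M^{2n})$. The manifold
$[m_\lambda(\eta)]$ dual to this class is defined up to bordism and is called a
virtual Chern submanifold; the empty partition gives $M^{2n}$ itself.
Feldman~\cite{F} expressed the Chern numbers of these manifolds through those
of the pair $(M^{2n},\eta)$ and derived their divisibility relations from the
Hattori--Stong theorem~\cite{Ht,St}. This settled, for stably almost complex
manifolds, a generalization of a problem of Hirzebruch proposed by Buchstaber
and Veselov.

In its algebraic form, Hirzebruch's problem~\cite{Hi} asks which systems of
integers are the Chern numbers of a \emph{connected} smooth projective variety.
Here congruences need not be the only restrictions, and for curves and surfaces
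they are not. Milnor showed that every cobordism class contains a disjoint
union of varieties (see~\cite{St2}). Connected representatives were found among
almost complex manifolds of real dimension at least four by Geiges~\cite{G},
and among symplectic manifolds of real dimensions six and eight by
Halic~\cite{Ha} and Pasquotto~\cite{P}. Johnston~\cite{J} constructed connected
varieties which are polynomial generators of the cobordism ring, and
Wilfong~\cite{W} and Solomadin and Ustinovskiy~\cite{SU} made such generators
toric. Buchstaber and Veselov~\cite{BV1} represented the coefficients of the
Chern--Dold character by theta divisors. They describe the general question,
now called the Milnor--Hirzebruch problem, as largely open~\cite{BV2}. For
pairs, Lee and Pandharipande~\cite{LP} computed the group generated by
varieties with vector bundles; there, differences and disjoint unions are
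allowed.

In this paper we prove that for $n\ge3$ every class in $\Omega^U_{2n}$ contains
a connected smooth projective variety, which may be taken simply connected
(Theorem~\ref{MH}). For $n\le 2$ the answer follows from known results, and we
record it as well. More generally, for $n\ge 3$ every pair $(M^{2n},\eta)$ is
bordant to a connected variety with an algebraic vector bundle, and this variety
can be obtained by blowing up any given variety with the same Todd genus. If
$1\le\mathrm{rk}\,\eta\le n-3$, the top Chern submanifold can also be made an
actual connected smooth subvariety, the zero locus of a section
(Theorem~\ref{general}). The bounds $n\ge 3$ and $\mathrm{rk}\,\eta\le n-3$ are
sharp.

The proof studies the changes of bordism class produced by sequences of
blow-ups over one point. Repeated blow-ups inside exceptional divisors were used
in~\cite{J,SU} to adjust the Milnor number, and by Paulsen and
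Schreieder~\cite{PS} to adjust Hodge numbers modulo an integer. It is also known
that differences of birational varieties generate the kernel of the Todd
genus~\cite{LM}. The difficulty is that a blow-up cannot be subtracted, so the
changes form a priori only a semigroup. We place products $Z\times\PP^1$ in the
exceptional fibre. After one such preparation, arbitrarily many copies of $Z$
can be blown up. This lets us show that no linear combination of Chern numbers
is monotone under our modifications, apart from the multiples of the Todd genus.
It follows that the semigroup is a group.

In Section 2 we compute the change of bordism class under a blow-up of
codimension two.

In Section 3 we construct the centres of our blow-ups.

In Section 4 we show that every class of Todd genus zero occurs as a change.

In Section 5 we deduce the solution of the Milnor--Hirzebruch problem.

In Section 6 we prove the general theorem on Chern submanifolds.

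\section{The increment of a blow-up}

A \emph{variety} will be a connected smooth complex projective variety. Smooth
divisors and centres of blow-ups may be disconnected. Bundles over varieties are
algebraic, and projective bundles parametrize lines. Put
$$
\Omega_n=\Omega^U_{2n},\qquad A^r_n=\Omega^U_{2n}\big((CP^\infty)^r\big),\qquad
\Omega=\bigoplus_n\Omega_n,\qquad A^r=\bigoplus_n A^r_n .
$$
An $n$-dimensional variety $X$ with a list $L=(L_1,\dots,L_r)$ of line bundles
defines a class $[X;L]\in A^r_n$. Let $K^r_n$ be the kernel of the Todd genus
$\Td:A^r_n\to\ZZ$, $[X;L]\mapsto\chi(\OO_X)$, and let $I\subset\Omega$ be the
ideal $\bigoplus_n K^0_n$.

We use the following standard facts~\cite{Ad,St2}. The ring $\Omega$ is
polynomial with one generator in each positive degree. A class of degree $k$ can
serve as a generator over $\QQ$ exactly when its Milnor number $s_k$ is
non-zero. The ring $\Omega$ is generated by the projective spaces and the smooth
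hypersurfaces of bidegree $(1,1)$ in $\PP^i\times\PP^j$. It is also generated by
the coefficients of the formal group law
$$
F(u,v)=u+v+\sum_{i,j\ge1}f_{ij}u^iv^j,\qquad f_{11}=-[\PP^1].
$$
The $\Omega$-module $A^r$ is free on the classes
$\beta_k=[\PP^{k_1}\times\dots\times\PP^{k_r};L]$, where $L_i$ is the hyperplane
bundle of the $i$-th factor. The Chern numbers, given by the monomials of degree
$n$ in the $c_j(X)$ and the $c_1(L_i)$, form a basis of
$\mathrm{Hom}(A^r_n,\QQ)$. Direct sum defines a surjection
$A^r_n\to\Omega^U_{2n}(BU(r))$.

Let $\mathcal P$ be the class of finite products of connected smooth
hypersurfaces in the spaces $\PP^i\times\PP^j$, $i,j\ge0$. It contains the
projective spaces, curves of every genus, and the blow-up $\mathbb F_1$ of
$\PP^2$ at a point. The next lemma is a variant of Milnor's argument for
disjoint unions.

\begin{Lemm}\label{cone}
Let $e\ge1$. The classes $[W;R]$, where $W\in\mathcal P$ has dimension $e$ and
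$R$ is a list of $r$ line bundles, generate the group $A^r_e$. The convex cone
which they span is the whole of $A^r_e\otimes\RR$.
\end{Lemm}
{\bf Proof.} The first claim follows from the facts above. For the second, make
$A^r$ a ring by $[W;R][W';R']=[W\times W';R\boxtimes R']$. The Pontrjagin ring
$H_*((CP^\infty)^r;\QQ)$ is generated by $H_2$, so $A^r\otimes\QQ$ is generated
by $\Omega$ and $A^r_1$.

For $e=1$ a curve of genus $g$ gives the vector
$(1-g,\deg R_1,\dots,\deg R_r)$, and these vectors span $\RR^{r+1}$ as a cone.
For $e\ge2$ the cone contains, by induction, the space of decomposable elements,
which is the hyperplane $s_e=0$. A hypersurface of degree $d$ in $\PP^{e+1}$ has
$s_e=d(e+2-d^e)$, and this takes both signs. \hfill$\Box$

\medskip
Let $\pi:\tilde Y\to Y$ be the blow-up of an $n$-dimensional variety along a
smooth centre $Z$ with normal bundle $N$, and let $E=\PP(N)$ be the exceptional
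divisor. Given a list $L$ on $Y$ and $a\in\ZZ^r$, put
$\tilde L_i=(\pi^*L_i)(-a_iE)$ and $R_i=L_i|_Z$. Consider the projective bundles
$P=\PP(N\oplus\OO)$ over $Z$ and $Q=\PP(\OO_E(-1)\oplus\OO)$ over $E$. Then
\begin{equation}\label{blow}
[\tilde Y;\tilde L]-[Y;L]=[Q;R_i\otimes\OO_E(a_i)]-[P;R_i\otimes\OO_P(a_i)].
\end{equation}
Indeed, blowing up $Z\times\{0\}$ in $Y\times\PP^1$ degenerates $Y$ to the union
of $\tilde Y$ and $P$, which meet transversally in $E$. Equation~(\ref{blow}) is
the double point relation of this family for the bundles $L_i(-a_iP)$, and Chern
numbers respect double point relations~\cite[Sections 1 and 2]{LP}.

The right side of~(\ref{blow}) makes sense for topological bundles over a stably
almost complex manifold $Z$, and it depends only on the bordism class of these
data. Taking $N=N_1\oplus N_2$ of rank two, we obtain homomorphisms
$$
\Delta_a:A^{r+2}_{n-2}\to K^r_n,\qquad
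[Z;N_1,N_2,R]\mapsto\Delta_a[Z;N_1,N_2,R].
$$
The values lie in $K^r_n$ because $\chi(\OO)$ is a birational invariant. By
(\ref{blow}), their Chern numbers are polynomials in $a$ and in the first Chern
classes of $N_1,N_2,R_i$.

\begin{Lemm}\label{ideal}
The image of $\Delta_0$ is the degree $n$ part of $IA^r$. Over $\QQ$ it is
spanned by the classes $\Delta_0[Z;N,\OO,R]$.
\end{Lemm}
{\bf Proof.} Write $\bar w$ and $u\ominus v$ for the inverse and the difference
in the formal group. Let $V_i$ be line bundles with cobordism Chern classes
$v_i$, and let $\zeta$ be the cobordism Chern class of $\OO(-1)$ on
$\PP(\bigoplus V_i)$. By Quillen's formula~\cite{Q}, the direct image of a power
series $\varphi(\zeta)$ is the power series
$\sum_i\varphi(v_i)\prod_{l\ne i}(v_l\ominus v_i)^{-1}$.

If $u,v$ are the Chern classes of $N_1,N_2$, the classes of $Q$ and $P$ in
$U^*(Z)$ are therefore
$$
\Big(\frac1u+\frac1{\bar u}\Big)\frac1{v\ominus u}
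+\Big(\frac1v+\frac1{\bar v}\Big)\frac1{u\ominus v}
\quad\text{and}\quad
\frac1{uv}+\frac1{\bar u\,(v\ominus u)}+\frac1{\bar v\,(u\ominus v)} .
$$
Their difference is the symmetric power series
$$
B(u,v)=\frac1{u\,(v\ominus u)}+\frac1{v\,(u\ominus v)}-\frac1{uv}
=\sum_{s,t\ge0}B_{st}u^sv^t .
$$
Hence, for $R$ pulled back from $W$,
\begin{multline}\label{coef}
\Delta_0[\PP^i\times\PP^j\times W;\OO(1,0),\OO(0,1),R]\\
=\sum_{s\le i,\ t\le j}B_{st}[\PP^{i-s}][\PP^{j-t}][W;R].
\end{multline}
By induction on $i+j$, the image of $\Delta_0$ in all degrees is $JA^r$, where
$J$ is the ideal generated by the $B_{st}$. In particular $J\subset I$.

The substitution $v=F(u,w)$ gives
\begin{equation}\label{fgl}
uvw\,B(u,v)=F(u,w)-w+uw/\bar w .
\end{equation}
So modulo $J$ the series $F(u,w)$ is linear in $u$, and by symmetry in $w$. Thus
$f_{ij}\in J$ for $i+j\ge3$, and $\Omega/J$ is generated as a ring by $[\PP^1]$.
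Since $\Td(\PP^1)=1$, we get $J=I$.

Now divide~(\ref{fgl}) by $u$ and put $u=0$. With the logarithm
$g(w)=w+\sum g_kw^{k+1}$, $g_k=[\PP^k]/(k+1)$, we obtain
$$
w^2B(0,w)=1/g'(w)+w/\bar w .
$$
Since $g(\bar w)=-g(w)$, the coefficient of $w^k$ in $w/\bar w$ is
$(1-(-1)^k)g_k$ modulo decomposable elements. Therefore, modulo such elements,
$$
B_{k-2,0}=B_{0,k-2}\equiv-\big(k+(-1)^k\big)g_k,\qquad k\ge2 .
$$
So $[\PP^1]$ and the $B_{s0}$ are polynomial generators of $\Omega\otimes\QQ$,
and the $B_{s0}$ generate the ideal $I\otimes\QQ$. Equation~(\ref{coef}) with
$j=0$ completes the proof. \hfill$\Box$

\begin{Th}\label{gen}
Let $n\ge2$. The images of the maps $\Delta_a$, $a\in\ZZ^r$, generate $K^r_n$.
The classes $\Delta_a[Z;N,\OO,R]$ span $K^r_n\otimes\QQ$.
\end{Th}
{\bf Proof.} Let $\Pi_n$ be the group of integer-valued polynomials of degree at
most $n$ in $m=(m_1,\dots,m_r)$. The Hilbert polynomial
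$$
h[X;L](m)=\chi(X,L^m),\qquad L^m=L_1^{m_1}\otimes\dots\otimes L_r^{m_r},
$$
defines, by the Riemann--Roch theorem, a homomorphism $h:A^r_n\to\Pi_n$. For
$x\in\Omega$ we have $h(x\beta_k)=\Td(x)\prod_i\binom{m_i+k_i}{k_i}$, and these
products of binomial coefficients form a basis of $\Pi_n$. So $h$ is onto, and
its kernel is the degree $n$ part of $IA^r$. In view of Lemma~\ref{ideal}, it
suffices to show that the polynomials $h(\Delta_a[Z;N,\OO,R])$ generate all
polynomials in $\Pi_n$ which vanish at $m=0$.

Put $e_l(b)=\binom{b+l-1}{l}$. For $2\le l\le n$ take $Z=\PP^{l-2}\times W$,
$N=\OO(-1)$, and $R$ pulled back from $W$. Embed $Z$ as the zero section in
$Y=\PP(N\oplus\OO\oplus\OO)$, and let $\mathcal I$ be its ideal. If
$b=\sum a_im_i\ge0$, then $\pi_*\OO(-bE)=\mathcal I^b$ and the higher direct
images vanish. Filtering $\OO/\mathcal I^b$ by the powers of $\mathcal I$, we
find
\begin{align*}
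h(\Delta_a[Z;N,\OO,R])(m)
&=-\sum_{s,t\ge0,\ s+t<b}\chi(\PP^{l-2},\OO(s))\,\chi(W,R^m)\\
&=-e_l(b)\,\chi(W,R^m).
\end{align*}
The first and last expressions are polynomials in $m$, so they agree for all
$m$. Thus our polynomials generate every product $e_l(\sum a_im_i)\,q$ with
$l\ge 2$ and $q\in\Pi_{n-l}$. The identities
$$
e_2(b)-e_2(-b)=b,\qquad e_2(b+b')-e_2(b)-e_2(b')=bb'
$$
then give $m_i$ and $m_im_jq$ for $q\in\Pi_{n-2}$. We have obtained all the
products $\prod_i e_{l_i}(m_i)$ with $0<\sum l_i\le n$, and they form a basis of
the required group. \hfill$\Box$

\section{Subvarieties of the exceptional fibre}

Fix a variety $X$ of dimension $n\ge3$, a list $L$ of $r$ line bundles on $X$,
and a point $p\in X$. A \emph{weight} is a vector $a\in\ZZ^r$ with all
$a_i\ge1$. A \emph{step} of weight $a$ blows up a smooth centre lying over $p$
and replaces each $L_i$ by $(\pi^*L_i)(-a_iE)$. The centre may be a divisor; in
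that case it equals $E$ and only the bundles change. A \emph{modification at}
$p$ is a finite sequence of steps. If it leads to $(Y,L')$, its
\emph{increment} is $[Y;L']-[X;L]$. Let $S\subset K^r_n$ be the set of all
increments. The positivity of the weights will be used in Section 6.

\begin{Lemm}\label{local}
The set $S$ depends only on $n$ and $r$, and it is closed under addition.
\end{Lemm}
{\bf Proof.} Given another triple of the same kind, identify coordinate balls
$U$ around the two points and trivialize the bundles over them. The centres of a
modification are compact complex submanifolds lying over $U$. So they can be
carried over one at a time, and they remain algebraic by Chow's theorem.

Choose Hermitian metrics on $TX$ and $L_i$ which are standard on $U$. Choose
metrics on $TY$ and $L'_i$ which agree with them outside the preimage of a
smaller ball. The increment of a Chern number is then the integral of a
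Chern--Weil form over the preimage of $U$, so it is the same for both triples.

To add two increments, perform the first modification at $p$ and the second at
a point over $p$. \hfill$\Box$

\medskip
Let $H_1,\dots,H_k$ be smooth divisors with normal crossings in a variety, and
let $Z=H_1\cap\dots\cap H_k$. We need two operations, after each of which $H_i$
denotes the strict transform. Their properties are read off in local
coordinates, in which all the subvarieties involved are coordinate subspaces.

\begin{itemize}
\item[(a)] Blow up a smooth $C\subset Z$ of positive codimension in $Z$. The
$H_i$ and the exceptional divisor $G$ have normal crossings. The new
intersection $Z$ is the blow-up of the old one along $C$, and $G$ cuts out its
exceptional divisor $E$. Each $\OO(H_i)|_Z$ is pulled back and twisted by $-E$.
\item[(b)] Let $G$ be a further smooth divisor having normal crossings with the
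$H_l$, and blow up $G\cap H_i$. Then $Z$ is unchanged, $\OO(H_i)|_Z$ is twisted
by $-(G\cap Z)$, and the other $\OO(H_l)|_Z$ are unchanged. The exceptional
divisor has normal crossings with the $H_l$ and cuts out the same divisor on $Z$
as $G$ did.
\end{itemize}

Call a variety of dimension $n-k$, $k\ge1$, a \emph{stratum} if, after some
sequence of blow-ups of $X$ over $p$, it is isomorphic to such an intersection
$H_1\cap\dots\cap H_k$ with all the $H_i$ lying over $p$.

\begin{Lemm}\label{strata}
Let $Z\in\mathcal P$, $\dim Z\le n-2$, and $0\le e\le n-1-\dim Z$. Then
$Z\times\PP^e$ is a stratum.
\end{Lemm}
{\bf Proof.} Blowing up $p$ shows that $\PP^{n-1}$ is a stratum. A connected
smooth divisor $C$ in a stratum is a stratum, since after~(a) it is the
intersection of $G$ with the $H_i$. In particular a point is a stratum.

Let $Z=H_1\cap\dots\cap H_k$ be any stratum with $k\ge2$. Choose a divisor $T$
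such that all the $T+H_i$ are very ample. General members $T_i\in|T+H_i|$ have
normal crossings with each other and with the $H_l$. Apply~(b) successively to
$T_1\cap H_1,\dots,T_k\cap H_k$. The normal bundle of $Z$ becomes
$\bigoplus_i\OO(H_i-T_i)|_Z=\OO(-T)|_Z^{\oplus k}$, so blowing up $Z$ produces
the exceptional divisor $Z\times\PP^{k-1}$. Passing to hyperplanes, we see that
$Z\times\PP^e$ is a stratum whenever $Z$ is a stratum and $\dim Z+e\le n-1$.

Finally, let $Z$ be a stratum and let $W\subset\PP^i\times\PP^j$ be a connected
smooth hypersurface with $\dim Z+\dim W\le n-2$. Then $Z\times\PP^i\times\PP^j$
is a stratum, and so is its divisor $Z\times W$. The lemma follows by induction
on the number of factors. \hfill$\Box$

\medskip
Let $\Sigma(Z)$ be the set of finite sums of smooth divisors on $Z$; repetitions
and the empty sum are allowed. By Bertini's theorem every line bundle on $Z$ has
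the form $\OO(D_1-D_2)$ with $D_1,D_2\in\Sigma(Z)$.

\begin{Lemm}\label{family}
Let $Z\in\mathcal P$ have dimension $n-2$, and let $R$ be a list of $r$ line
bundles on $Z$. There is a line bundle $N_0$ on $Z$ with the following
properties, for all $D,D'\in\Sigma(Z)$ and all weights $a$.
\begin{itemize}
\item[\rm(i)] For some $s\in S$ and all integers $q\ge0$ we have
$$s+q\,\Delta_a[Z;N_0(-D),\OO,R]\in S.$$
\item[\rm(ii)] The class $\Delta_a[Z;N_0(-D-D'),\OO(-D'),R(-D')]$ lies in $S-S$.
\end{itemize}
\end{Lemm}
{\bf Proof.} By Lemma~\ref{strata} some modification contains a divisor
$H\cong Z\times\PP^1$ over $p$. Let $N$ and $R'_i$ be the restrictions to
$Z\times\{t\}$ of $\OO(H)$ and of the current bundles. They do not depend on
$t\in\PP^1$.

Let $G\subset Z$ be a smooth divisor. A step of weight $b$ with centre
$G\times\PP^1$ leaves the strict transform of $H$ isomorphic to $H$. It replaces
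$N$ by $N(-G)$ and $R'_i$ by $R'_i(-b_iG)$, so it twists $R'_i\otimes N^{-2}$ by
$(2-b_i)G$. Using $b_i\in\{1,2,3\}$ we can twist any one of the bundles
$R'_i\otimes N^{-2}$ by $\pm G$ and keep the others fixed. We can therefore
arrange that $R'_i\otimes N^{-2}\cong R_i$ for all $i$. Let $N_0$ be the value
of $N$ at this moment.

Next make the steps of weight $(2,\dots,2)$ given by the summands $G$ of $D$,
and then one step of weight $(2,\dots,2)$ with centre $H$. Now $N=N_0(-D)$ and
$R'_i=R_i$. Let $s$ be the increment so far.

The subvarieties $Z\times\{t\}$ are disjoint. The normal bundle of each is an
extension of $N_0(-D)$ by $\OO$, and it splits topologically. Blowing up $q$ of
them with weight $a$ proves~(i).

For~(ii), fix $t$ and make steps of weight $(1,\dots,1)$ along the summands $G$
of $D'$, taken inside the successive strict transforms of $Z\times\{t\}$. These
transforms are isomorphic to $Z$. Each step tensors their normal bundle and each
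$R'_i$ by $\OO(-G)$ (see~\cite[B.6.10]{Fu}). A last step of weight $a$ along the
strict transform adds the class in~(ii), which is thus a difference of two
elements of $S$. \hfill$\Box$

\section{Realization of the increments}

\begin{Th}\label{main}
Let $X$ be a variety of dimension $n\ge3$, let $L$ be a list of $r\ge0$ line
bundles on $X$, and let $p\in X$. Every class in $A^r_n$ with Todd genus
$\Td(X)$ equals $[Y;L']$ for some modification $(Y,L')$ of $(X,L)$ at $p$.
\end{Th}
{\bf Proof.} We have to show that $S=K$, where $K=K^r_n$. Put $j=n-2$.

\smallskip
\emph{1. The group $S-S$ equals $K$.} Suppose that the Chern numbers of
$f(t)\in K$ are polynomials in $t\in\ZZ$. Then a finite difference of $f$ of
high order vanishes. So if $f(t)\in S-S$ for all $t\ge1$, then also
$f(0)\in S-S$. We apply this observation three times.

Fix $Z\in\mathcal P$ of dimension $j$, a list $R$, a weight $a$ and
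$D'\in\Sigma(Z)$. Any line bundle can be written as $N_1=N_0(-D_1+D_2-D')$ with
$D_1,D_2\in\Sigma(Z)$. By Lemma~\ref{family}(ii),
$$
\Delta_a[Z;N_1(-tD_2),\OO(-D'),R(-D')]\in S-S
$$
for $t\ge1$, and hence for $t=0$. Since $R$ is arbitrary, $S-S$ contains
$\Delta_a[Z;N_1,\OO(-D'),R]$ for all $N_1$, $R$ and $D'$. The same argument in
the second variable replaces $\OO(-D')$ by an arbitrary line bundle $N_2$.
Finally, for any $a\in\ZZ^r$ and large $k$, the vectors $a+t(k,\dots,k)$ with
$t\ge1$ are weights, so the restriction on $a$ can be dropped. By
Lemma~\ref{cone}, $S-S$ contains the image of every $\Delta_a$. By
Theorem~\ref{gen} it equals $K$.

\smallskip
\emph{2. A homomorphism $\ell:K\to\RR$ which is non-negative on $S$ is zero.}
Fix a weight $a$ and put $\psi[Z;N,R]=\ell(\Delta_a[Z;N,\OO,R])$. This is a
homomorphism $A^{r+1}_j\to\RR$, so
$$
\psi[Z;N,R]=\sum_{i=0}^j\langle c_1(N)^i\,\Phi_i,[Z]\rangle ,
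$$
where $\Phi_i$ is a real homogeneous polynomial of degree $j-i$ in the Chern
classes of $Z$ and of the bundles in $R$. Suppose that $\psi\ne0$, and let $d$
be the largest index with $\Phi_d\ne0$.

Letting $q\to\infty$ in Lemma~\ref{family}(i), we obtain
$\psi[Z;N_0(-D),R]\ge0$. Replace $D$ by $tD$ and let $t\to\infty$. This gives
\begin{equation}\label{ineq}
(-1)^d\langle D^d\,\Phi_d,[Z]\rangle\ge0
\end{equation}
for all $Z\in\mathcal P$ of dimension $j$, all $R$ and all $D\in\Sigma(Z)$.
There are three cases.

Suppose that $d<j$. Take $Z=W\times\PP^d$ with $W\in\mathcal P$, pull $R$ back
from $W$, and let $D=W\times\PP^{d-1}$ (or $D=0$ if $d=0$). Then~(\ref{ineq})
says that $(-1)^d\langle\Phi_d,[W]\rangle\ge0$ for all $W$ and $R$. Since
$\dim W=j-d\ge1$, Lemma~\ref{cone} gives $\Phi_d=0$, a contradiction.

Suppose that $d=j\ge2$, so that $\Phi_d$ is a non-zero constant. Take
$Z=\mathbb F_1\times\PP^{j-2}$ and
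$D=C\times\PP^{j-2}+\mathbb F_1\times\PP^{j-3}$, omitting the second summand if
$j=2$. Here $C\subset\mathbb F_1$ is a smooth curve with $C^2=1$ or $C^2=-1$.
Then $D^j=\binom j2C^2$ takes both signs, which contradicts~(\ref{ineq}).

Suppose that $d=j=1$, so that $n=3$. Then $\Phi_1$ is a constant, and it is
negative by~(\ref{ineq}). Make three steps of weight $(1,\dots,1)$. Their
centres are the point $p$, a line in the exceptional plane, and the strict
transform of this plane. Let $(Y,L')$ be the result. The exceptional divisor
over the line is a rational ruled surface, and its fibre $f$ satisfies
$c_1(Y)\cdot f=1$ and $c_1(L'_i)\cdot f=1-1=0$. If $\sigma$ is a section of this
surface, then for all large $t$ the class $\sigma+tf$ contains a smooth rational
curve $C_t$. The degrees of the $L'_i$ on $C_t$ do not depend on $t$. The normal
bundle of $C_t$ in $Y$ has degree $t+t_0$ for a constant $t_0$, so it is
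topologically $\OO(t+t_0)\oplus\OO$. A fourth step, with centre $C_t$ and weight
$a$, therefore gives an element of $S$ on which $\ell$ equals
$\Phi_1t+\mathrm{const}$. This is negative for large $t$, again a contradiction.

Thus $\psi=0$ for every weight $a$. Since $\psi$ is polynomial in $a$, the same
holds for all $a\in\ZZ^r$. By Theorem~\ref{gen}, $\ell=0$.

\smallskip
\emph{3. The semigroup $S$ is a group.} By part 2 the convex cone spanned by $S$
lies in no closed half-space, so it is all of $K\otimes\RR$. Let $s\in S$. By
Carath\'eodory's theorem $-s$ is a non-negative combination of linearly
independent elements of $S$. The coefficients are then rational, so $-ms\in S$
for some integer $m\ge1$. Hence $-s=(m-1)s+(-ms)\in S$, and $S=S-S=K$.
\hfill$\Box$

\begin{Rem}
For $r=0$ the theorem says that in dimension at least three the cobordism
classes of the varieties birational to $X$ are exactly the classes of Todd genus
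$\Td(X)$. In particular, every class of Todd genus one contains a rational
variety. The theorem fails for surfaces, where a blow-up always lowers $c_1^2$.
\end{Rem}

\section{The Milnor--Hirzebruch problem}

\begin{Th}\label{MH}
Let $\alpha\in\Omega^U_{2n}$ and $t=\Td(\alpha)$.
\begin{itemize}
\item[\rm(i)] If $n\ge3$, then $\alpha$ contains a connected smooth projective
variety. It contains one which is simply connected, and one which is of general
type.
\item[\rm(ii)] If $n=2$, then $\alpha$ contains a connected smooth projective
surface if and only if $c_1^2(\alpha)\le\max(8t,9t)$.
\item[\rm(iii)] If $n=1$, then $\alpha$ contains a connected smooth projective
curve if and only if $t\le1$.
\end{itemize}
\end{Th}
{\bf Proof.} (i) Blow-ups preserve the fundamental group and the Kodaira
dimension. By Theorem~\ref{main} it is enough to find, for each of the two
properties, one $n$-dimensional variety with that property and with Todd genus
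$t$.

For $t\ge1$ take a smooth hypersurface of bidegree $(3,t)$ in
$\PP^2\times\PP^1$. For $t\le0$ take one of bidegree $(4,2-t)$ in
$\PP^3\times\PP^1$. These have Todd genus $t$ and are simply connected by the
Lefschetz theorem. Multiplying by a projective space gives dimension $n$.

For general type it suffices to treat $n=3$, since multiplying by a curve of
genus two only changes the sign of the Todd genus. For $t<0$ take a product of
curves of genera $2,2,1-t$. For $t\ge0$ take three curves of genera $g_i\ge2$
with involutions whose quotients have genera $h_i\le 1$, and divide their
product by the diagonal involution. The quotient has ample canonical class and
only terminal singularities, of type $\frac12(1,1,1)$. Its resolution is thus of
general type, and counting invariant holomorphic forms gives its Todd genus
$$
\tfrac12\Big(\prod_i(1-g_i)+\prod_i(1+g_i-2h_i)\Big).
$$
The pairs $(g_i,h_i)=(2,0),(2,1),(t+1,1)$ give any $t\ge1$. Three copies of
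$(2,1)$ give $t=0$; this is an example of Ein and Lazarsfeld~\cite{EL}.

(ii) The class is determined by $c_1^2$ and $t$. Blowing up a point lowers
$c_1^2$ by one and preserves $t$. By the classification of surfaces and the
Bogomolov--Miyaoka--Yau inequality~\cite{BHPV}, a minimal surface is either
ruled with $c_1^2=8t$, or has $t\ge0$ and $c_1^2\le9t$. This proves necessity.
The bound is attained for $t\le0$ by the product of $\PP^1$ with a curve of
genus $1-t$. For every $t\ge1$ a surface with $c_1^2=3c_2=9t$ was found by
Cartwright and Steger~\cite{CS}.

(iii) A curve of genus $g$ has $t=1-g$. \hfill$\Box$

\begin{Cor}
In every real dimension $2n\ge6$, the Chern numbers of closed simply connected
K\"ahler, complex or symplectic manifolds are exactly the systems of integers
which satisfy the Hattori--Stong congruences.
\end{Cor}
{\bf Proof.} These congruences characterize the Chern numbers of the classes in
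$\Omega^U_{2n}$~\cite{Ht,St}. A smooth projective variety carries all three
structures, with the same Chern classes. \hfill$\Box$

\begin{Rem}
The cobordism classes of the tangent and normal virtual Chern submanifolds
depend only on the class of the manifold~\cite[Remark 3.2]{F}. Hence for $n\ge3$
their Chern numbers take the same values on connected varieties as on all stably
almost complex manifolds.
\end{Rem}

\section{Chern submanifolds of connected varieties}

\begin{Th}\label{general}
Let $\eta$ be a complex vector bundle of rank $r$ over a closed stably almost
complex manifold $M^{2n}$, $n\ge3$. Let $X$ be any $n$-dimensional variety with
$\Td(X)=\Td(M^{2n})$.
\begin{itemize}
\item[\rm(i)] There are a variety $Y$, obtained from $X$ by blow-ups with smooth
centres, and an algebraic vector bundle $V$ on $Y$ such that $(Y,V)$ is bordant
to $(M^{2n},\eta)$. In particular $[m_\lambda(V)]=[m_\lambda(\eta)]$ in $\Omega$
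for all $\lambda$.
\item[\rm(ii)] If $1\le r\le n-3$, the pair $(Y,V)$ can be chosen so that $V$
has a section whose zero scheme is a connected smooth subvariety of codimension
$r$.
\end{itemize}
\end{Th}
{\bf Proof.} Let $\alpha\in\Omega^U_{2n}(BU(r))$ be the class of
$(M^{2n},\eta)$. For~(i), lift $\alpha$ to $A^r_n$, apply Theorem~\ref{main} to
$X$ with trivial line bundles, and put $V=\bigoplus L'_i$.

For~(ii) we use the Gysin exact sequence
$$
\Omega^U_{2n}(BU(r-1))\longrightarrow\Omega^U_{2n}(BU(r))
\stackrel{\varepsilon}{\longrightarrow}\Omega^U_{2n-2r}(BU(r)).
$$
The first map adds a trivial line bundle. The map $\varepsilon$ takes a pair to
the zero set of a transversal section, together with the restricted bundle. We
first realize $\varepsilon(\alpha)$ and then correct the remainder.

The class $\mathcal P$ contains surfaces of every Todd genus: the products of
$\PP^1$ with curves, and the hypersurfaces of bidegree $(3,t)$ used above.
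Choose such a surface $W$ with $\Td(W)=\Td(\varepsilon(\alpha))$. By
Lemma~\ref{strata}, after some blow-ups of $X$ we have divisors with normal
crossings such that
$$
Z=H_1\cap\dots\cap H_r\cong W\times\PP^{n-r-2}.
$$
Since $\dim Z\ge3$, Theorem~\ref{main} gives a modification of $Z$, with the
bundles $\OO(H_i)|_Z$, whose class is a lift of $\varepsilon(\alpha)$ to
$A^r_{n-r}$.

Every step of this modification is induced by blow-ups of the ambient variety.
Indeed, let the step have centre $C$ and weight $a$. Apply operation~(a) to $C$.
Then apply operation~(b) $a_i-1$ times to each $H_i$, always taking for $G$ the
most recent exceptional divisor. This blows up $Z$ along $C$ and twists
$\OO(H_i)|_Z$ by $-a_iE$, as required.

We arrive at a variety $Y_1$ with the bundle $V_1=\bigoplus\OO(H_i)$. Its
canonical section $s$ vanishes transversally along the connected subvariety $Z$,
and $\varepsilon[Y_1,V_1]=\varepsilon(\alpha)$. By exactness,
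$\alpha-[Y_1,V_1]$ is the image of a class $\delta\in A^{r-1}_n$, and
$\Td(\delta)=0$.

Choose a point $q\in Y_1\setminus Z$. Choose a Zariski neighbourhood $U$ of $q$,
disjoint from $Z$, over which $V_1$ has a frame beginning with $s$. Apply
Theorem~\ref{main} at $q$ to $r-1$ trivial line bundles. We obtain
$\pi:Y\to Y_1$ and bundles $\OO(-D_1),\dots,\OO(-D_{r-1})$ with increment
$\delta$, where the $D_i$ are effective divisors over $q$. Let
$V\subset\pi^*V_1$ be the locally free subsheaf which equals $\pi^*V_1$ away
from $\pi^{-1}(q)$ and, in the chosen frame, equals
$$
\OO\oplus\OO(-D_1)\oplus\dots\oplus\OO(-D_{r-1})
$$
over $U$. Then $s$ is a section of $V$ with the same zero scheme as before. The
Chern--Weil argument of Lemma~\ref{local} shows that $[Y,V]-[Y_1,V_1]$ has the
same Chern numbers as the image of $\delta$. Chern numbers determine the classes
in $\Omega^U_{2n}(BU(r))$, so $[Y,V]=\alpha$. \hfill$\Box$

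\begin{Cor}\label{free}
Let $n\ge3$ and $r\ge0$. For each partition $\lambda$ with at most $r$ parts and
$0\le|\lambda|\le n$, choose an arbitrary class
$\alpha_\lambda\in\Omega_{n-|\lambda|}$. There are a simply connected
$n$-dimensional variety $Y$ and an algebraic vector bundle $V$ of rank $r$ on
$Y$ such that $[m_\lambda(V)]=\alpha_\lambda$ for all these $\lambda$.
\end{Cor}
{\bf Proof.} For a partition $\mu$ with at most $r$ parts, let $\eta_\mu$ be the
sum of the hyperplane bundles on $\PP^{\mu_1}\times\dots\times\PP^{\mu_r}$. If
$|\lambda|\ge|\mu|$, then $[m_\lambda(\eta_\mu)]$ is $1$ for $\lambda=\mu$ and
$0$ otherwise. Solving a unitriangular system, we find a combination of these
pairs, with coefficients in $\Omega$, whose Chern submanifolds are the
$\alpha_\lambda$. Now apply Theorem~\ref{general}(i), with the simply connected
$X$ constructed in the proof of Theorem~\ref{MH}. \hfill$\Box$

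\medskip
Thus on connected varieties of dimension at least three, the only restrictions
on the Chern numbers of the Chern submanifolds $[m_\lambda(V)]$, with $\lambda$
as above, are the Hattori--Stong congruences for each of them separately. These
are the integrality conditions of~\cite[Corollary 5.1]{F}. No further congruence
and no inequality appears.

\begin{Rem}
The hypotheses of Theorem~\ref{general} cannot be weakened. The Todd genus is a
birational invariant, and the bound $n\ge3$ is necessary by Theorem~\ref{MH}. By
Corollary~\ref{free} the top Chern submanifold $[c_r(\eta)]$ can be any class in
$\Omega_{n-r}$. For $0\le n-r\le2$ not every such class contains a connected
variety, so the bound in~{\rm(ii)} is necessary too.
\end{Rem}

\section*{Conclusion}

Theorem~\ref{MH} determines the Chern numbers of connected smooth projective
varieties in all dimensions, and Theorem~\ref{general} does the same for
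varieties with a vector bundle in dimension at least three. We have not treated
vector bundles on surfaces, where the Hodge index theorem imposes further
inequalities.

The varieties constructed here are in general far from minimal, so the results
say nothing about the geography of minimal models. The convexity argument of
Section 4 also gives no explicit bound for the number of blow-ups. It would be
of interest to bound this number in terms of the prescribed Chern numbers.

\end{document}
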